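\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{proposition}[theorem]{\bf Proposition}
\def \R {{\mathbb{R}}}
\def \E {{\mathbb{E}}}
\def \P {{\mathbb{P}}}
\def \L {{\mathscr{L}}}
\def \a {{\mathfrak{a}}}
\def \g {{\mathfrak{g}}}
\def \cS {{\mathcal{S}}}
\def \cC {{\mathcal{C}}}
\def \cH {{\mathcal{H}}}
\def \K {{\mathcal{K}}}
\def \V {{\mathcal{V}}}
\def \ia {{\mathsf{a}}}
\def \eps {{\varepsilon}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{Sharp Estimates for Hypoelliptic Diffusions on Reductive Lie Groups and applications to Linear Stochastic Equations}
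\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove pointwise lower and upper bounds, for large times, for the fundamental solution of every left-invariant parabolic H\"ormander operator with drift on a connected reductive Lie group, such as $SL(n,\R)$ or $GL^+(n,\R)$. The two bounds differ only by a multiplicative constant. They hold throughout the interior of the large deviation range, uniformly up to the walls of the Weyl chamber. No symmetry, ellipticity or controllability is assumed.

The exponent is the Legendre transform of a principal eigenvalue, and the polynomial factor is determined by the attainable set of the associated control system. Both bounds are obtained from Harnack chains of bounded length, which reduce the problem to a spherical Fourier integral on a Levi subgroup.
\end{abstract}

\section{Introduction}

The model for two-sided heat kernel bounds is Aronson's theorem \cite{Ar}. For a uniformly parabolic equation in divergence form on $\R^n$ it places the fundamental solution between two Gaussians:
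\begin{equation}\label{e-aronson}
 c\,t^{-n/2}e^{-C|x-\xi|^2/t}\le \Gamma(x,t;\xi,0)\le C\,t^{-n/2}e^{-c|x-\xi|^2/t}.
\end{equation}
For sums of squares of vector fields the same pattern holds locally, in terms of the Carnot--Carath\'eodory distance \cite{JS,VSC}. When a drift is needed in H\"ormander's condition, the exponent is replaced by the value function $\Psi$ of a control problem with quadratic cost \cite{BP,DM}. Cibelli, Polidoro and Rossi \cite{CPR} carried out this program for the Geman--Yor operator
\begin{equation}\label{e-GY}
 (x\partial_x)^2+x\partial_y-\partial_t
\end{equation}
and for its versions with variable coefficients; see also \cite{AMP,PP}. Here the underlying group, the affine group of the line, has exponential growth. Their bounds have the form $t^{-2}\exp(-c^{\pm}\Psi)$, with $\Psi$ evaluated at slightly shifted points, and hold on bounded time intervals.

Bounds of this type have two limitations. The constants $c^\pm$ differ, so the ratio of the two bounds is exponentially large in the tails. Moreover, they break down for large times. The kernel of \eqref{e-GY} decays like $t^{-3/2}$, not $t^{-2}$, at a fixed interior point of its support \cite{MY}. On hyperbolic space the heat kernel decays exponentially on the diagonal, where $\Psi$ vanishes. One would like to know the true size of the kernel, and what part of it the control system still determines.

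In this article we answer these questions, for large times, for the operators
\begin{equation}\label{e-main}
 \L=\sum_{j=1}^d X_j^2+X_0-\partial_t ,
\end{equation}
where $X_0,\dots,X_d$ are arbitrary left-invariant vector fields on a reductive Lie group $G$, subject only to H\"ormander's condition. For a matrix group, the kernel $p_t$ of $\L$ is the density of the solution of the linear stochastic equation
\begin{equation}\label{e-sde}
 dg_t=g_tX_0\,dt+\sqrt2\,\sum_{j=1}^d g_tX_j\circ dB^j_t,\qquad g_0=e .
\end{equation}
The Geman--Yor process is the simplest non-commutative equation of this form.

Our main result is the estimate
\begin{equation}\label{e-intro}
 p_t(g)\asymp t^{-\ell/2}\prod_{\alpha\in\Sigma_0^{++}}\frac{1+\ip{\alpha}{H}}{t}\;
 \exp\Big(-2\ip{\rho}{H}-t\,I(H/t)\Big),
\end{equation}
where $\asymp$ means that the ratio of the two sides is bounded above and below. Here $\ell$ is the real rank of $G$, and $H$ is the Cartan projection of $g$, that is, for matrices, the vector of the logarithms of the singular values. The function $I$ is analytic and strictly convex. The product runs over a set of roots which is read off from the attainable set of the control system. It may be the set of all positive indivisible roots, or empty, or intermediate. Theorem \ref{th-main} gives the precise range of validity. For the Laplace--Beltrami operator of a symmetric space, \eqref{e-intro} is the estimate of Anker and Ji \cite{AJ}.

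\medskip

The statements are in Section \ref{s-results}, and Section \ref{s-appl} contains examples and a discussion of earlier work. In Section \ref{s-hypo} we prove an invariant Harnack inequality, describe the attainable set and construct the Harnack chains. Section \ref{s-spec} studies the eigenvalue problem that defines $I$. The lower bound is proved in Section \ref{s-lower}, the upper bound and the remaining statements in Section \ref{s-upper}.

\subsection{Invariance properties and main results}\label{s-results}

Let $G$ be a noncompact connected Lie group with reductive Lie algebra $\g$, whose commutator subgroup has finite center. We use \cite{Kn} for the structure theory. Let $G=KAN$ be an Iwasawa decomposition, with $A=\exp\a$ and $\ell=\dim\a$. We identify $\a$ with its dual by the usual inner product. We denote by $\Sigma$ and $\Sigma^+$ the roots and the positive roots, by $\g_\alpha$ the root spaces, by $m_\alpha$ their dimensions, and by $\overline{\a^+}$ the closed positive chamber. We set $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. The centralizer and the normalizer of $\a$ in $K$ are $M$ and $M'$, and $W=M'/M$ is the Weyl group. The Cartan projection $\kappa(g)\in\overline{\a^+}$ and the Iwasawa projection $\ia(g)\in\a$ are defined by
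$$g\in Ke^{\kappa(g)}K,\qquad g\in Ke^{\ia(g)}N .$$

Our only assumption on $\L$ is
\begin{equation}\label{e-H}
 \mathrm{Lie}\{X_1,\dots,X_d,X_0-\partial_t\}=\g\oplus\R\,\partial_t .
\end{equation}
If $G$ is semisimple, it just says that $X_0,\dots,X_d$ generate $\g$. By H\"ormander's theorem \cite{Ho}, the process \eqref{e-sde} has a smooth density $p_t$ with respect to Haar measure. By left invariance, the fundamental solution of $\L$ is $\Gamma(x,t;\xi,s)=p_{t-s}(x^{-1}\xi)$. The sets
$$\cS=\{(t,g):\ t>0,\ p_t(g)>0\},\qquad S=\{g:\ p_t(g)>0\ \text{for some }t>0\}$$
are open subsemigroups of $\R\times G$ and of $G$. They depend only on the control system
\begin{equation}\label{e-control}
 \dot\gamma=X_0(\gamma)+\sum_{j=1}^d\omega_jX_j(\gamma),\qquad\gamma(0)=e ,
\end{equation}
see Remark \ref{r-att}. In general $S\ne G$.

Call an element of $\g$ \emph{hyperbolic} if it is conjugate to an element of $\a$. By Lemma \ref{l-compact}, $S$ contains the exponential of a hyperbolic element. \emph{We fix a hyperbolic $Z$ with $e^Z\in S$ whose centralizer has the largest possible dimension.} After conjugating the Iwasawa decomposition, we assume that $Z\in\overline{\a^+}$. Put
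$$\Sigma_0=\{\alpha\in\Sigma:\ \ip{\alpha}{Z}=0\},\qquad \Sigma_0^+=\Sigma_0\cap\Sigma^+,\qquad
\Sigma_0^{++}=\{\alpha\in\Sigma_0^+:\ \alpha/2\notin\Sigma\},$$
and let $W_0\subset W$ be the group generated by the reflections in the roots of $\Sigma_0$. In the terminology of San Martin and Tonelli \cite{SMT,SM}, $\Sigma_0$ describes the flag type of $S$. If $S=G$ we take $Z=0$, and then $\Sigma_0=\Sigma$.

For $\mu,v\in\a$ we define
\begin{equation}\label{e-Lambda}
 \Lambda(\mu)=\lim_{t\to\infty}\frac1t\log\E\,e^{\ip{\mu}{\ia(g_t)}},\qquad
 I(v)=\sup_{\mu\in\a}\big(\ip{\mu}{v}-\Lambda(\mu)\big).
\end{equation}

\begin{proposition}\label{p-Lambda}
The limit in \eqref{e-Lambda} exists. The function $\Lambda$ is real analytic with positive definite Hessian, and $\lambda\mapsto\Lambda(\lambda-\rho)$ is $W_0$-invariant. The set $\V:=\nabla\Lambda(\a)$ is open and convex, $I$ is real analytic on $\V$, and
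\begin{equation}\label{e-V}
 \V=\{H/t:\ H\in\a,\ (t,e^H)\in\cS\}.
\end{equation}
\end{proposition}

Thus $\V$ is the open set of velocities that the control system can sustain. Set
\begin{equation}\label{e-F}
 F(t,H)=t^{-\ell/2}\prod_{\alpha\in\Sigma_0^{++}}\frac{1+\ip{\alpha}{H}}{t}\;e^{-tI(H/t)} .
\end{equation}
Note that $SA$ and $AS$ are open neighborhoods of the identity.

\begin{theorem}\label{th-main}
Assume \eqref{e-H}. Let $\K\subset\V$, $\Omega\subset G$, $\Omega_+\subset SA$ and $\Omega_-\subset AS$ be compact sets. There are positive constants $c,C,T$ such that, for every $t\ge T$ and every $H\in\overline{\a^+}$ with $H/t\in\K$,
\begin{align}
 p_t(xe^Hy)&\ge c\,e^{-2\ip{\rho}{H}}F(t,H) &&\text{for all } x\in\Omega_+,\ y\in\Omega_-,\label{e-lower}\\
 p_t(xe^Hy)&\le C\,e^{-2\ip{\rho}{H}}F(t,H) &&\text{for all } x,y\in\Omega.\label{e-upper}
\end{align}
If instead $\K\subset\a$ is a compact set disjoint from $\overline\V$, then $p_t(g)=0$ whenever $t$ is large and $\kappa(g)/t\in\K$.
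\end{theorem}

With $\Omega=K$, the upper bound applies to every $g$ with $\kappa(g)/t\in\K$. So does the lower bound when $S=G$. In general the restriction on $\Omega_\pm$ is necessary: if $x\notin SA$, then $p_t(xe^H)=0$ for all $t$ and $H$, and similarly for $y\notin AS$.

The statement is simplest when the drift is not needed in \eqref{e-H}. This case contains all left-invariant Laplacians and sub-Laplacians, with arbitrary drift.

\begin{corollary}\label{c-strong}
Suppose that $X_1,\dots,X_d$ generate $\g$. Then $\Sigma_0=\Sigma$, $\V=\a$, and the following hold with $H=\kappa(g)$.
\begin{description}
\item[i)] For every $R>0$, the estimate \eqref{e-intro} holds uniformly for $t\ge1$ and $|H|\le Rt$.
\item[ii)] If $G$ is semisimple, there are $c,C>0$ such that, for all $t\ge1$ and all $g\in G$,
$$c\,Q(t,H)\,e^{-C|H|^2/t}\le p_t(g)\le C\,Q(t,H)\,e^{-c|H|^2/t},$$
where $Q(t,H)=t^{-\ell/2}\,e^{t\Lambda(-\rho)-\ip{\rho}{H}}\prod_{\alpha\in\Sigma_0^{++}}\frac{1+\ip{\alpha}{H}}{t}$.
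\end{description}
\end{corollary}

\subsection{Applications to linear stochastic equations}\label{s-appl}

Theorem \ref{th-main} gives the local law of all the singular values of $g_t$. For fixed $r>0$ and $t,H$ as in the theorem,
\begin{equation}\label{e-sing}
 \P\big(|\kappa(g_t)-H|\le r\big)\asymp F(t,H).
\end{equation}
To see this, integrate \eqref{e-upper} and \eqref{e-lower} in the coordinates $k_1e^{H'}k_2$, taking $\Omega=K$ and, for $\Omega_\pm$, a small neighborhood of $e$ in $K$. In both cases the region $|H'-H|\le r$ has Haar measure $\asymp e^{2\ip{\rho}{H}}$.

In the following examples we use Remark \ref{r-att}. It shows that $S$ is the interior of $\overline S$, and that the semigroup $\overline S$ contains $\exp(sX_0)$ for $s\ge0$ and $\exp(sX_j)$ for $s\in\R$, $j\ge1$.

\medskip
\noindent\emph{The Geman--Yor process with feedback.} On $SL(2,\R)$ let
$$X_1=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad X_0=\begin{pmatrix}0&1\\ \eps&0\end{pmatrix}.$$
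For $\eps=0$ the process stays in the triangular group, and $\L$ is the operator \eqref{e-GY}. For $\eps\neq0$ condition \eqref{e-H} holds. If $\eps>0$, the open set $S$ consists of matrices with non-negative entries, so $e\notin S$ and $\Sigma_0=\emptyset$. If $\eps<0$, then $\exp(sX_0)$ is periodic, so $\overline S$ contains the group generated by $\exp(\R X_0)$ and $\exp(\R X_1)$, and $S=G$. With $r=2\log\|g\|$, the theorem gives
$$p_t(g)\asymp t^{-1/2}e^{-r-tI(r/t)}\quad(\eps>0),\qquad
p_t(g)\asymp(1+r)\,t^{-3/2}e^{-r-tI(r/t)}\quad(\eps<0).$$
The Geman--Yor operator lies at the transition between these two behaviors.

\medskip
\noindent\emph{Assets with transfers.} Consider $n$ log-normal accounts which exchange wealth at rates $c_{ij}\ge0$, $i\ne j$:
$$dV^j_t=\sum_i c_{ij}V^i_t\,dt+\sqrt2\,\sigma_jV^j_t\circ dB^j_t,\qquad\sigma_j>0 .$$
The flow solves \eqref{e-sde} on $GL^+(n,\R)$, with $X_0=(c_{ij})$ and $X_j=\sigma_jE_{jj}$. Condition \eqref{e-H} holds if the graph of transfers is strongly connected.

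Suppose first that transfers occur exactly for $|i-j|=1$. Then $S$ consists of totally positive matrices. These have simple spectrum, so $\Sigma_0=\emptyset$ and the polynomial factor in \eqref{e-F} is $t^{-n/2}$.

Suppose next that $c_{ij}>0$ for all $i\ne j$. Conjugating $X_0$ by diagonal matrices and rescaling, we find that $\exp(sE_{ij})\in\overline S$ for $s\ge0$. Hence $\overline S$ contains the exponential of every matrix with non-negative off-diagonal entries, and $e^Z\in S$ for the matrix $Z$ whose entries all equal $1$. This $Z$ has a centralizer of maximal dimension, because elements of $S$ have positive entries and so a simple top eigenvalue. The polynomial factor is now
$$t^{-n/2}\prod_{2\le i<j\le n}\frac{1+H_i-H_j}{t}.$$

\medskip
\noindent\emph{Kinetic Brownian motion on hyperbolic space.} On the frame bundle $SO_0(n,1)$, $n\ge2$, let $X_0$ generate the geodesic flow and let $X_1,\dots,X_d$ generate the rotations of the frame. Using broken geodesics, one sees that $\cS=\{(t,g):r<t\}$, where $r$ is the distance of the base point of $g$ from the origin. Hence $\V=\,]-1,1[$ and, for every $\eps>0$,
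$$p_t(g)\asymp(1+r)\,t^{-3/2}e^{-(n-1)r-tI(r/t)}\qquad\text{for large }t\text{ and } r\le(1-\eps)t .$$

\subsubsection{Comparison with literature}

The closest result is that of Anker and Ji \cite{AJ}. They proved part i) of Corollary \ref{c-strong} for the Laplace--Beltrami operator of $G/K$, for which $I(v)=|v-2\rho|^2/4$. Anker and Ostellari \cite{AO} removed the restriction $|H|\le Rt$ in that case. Trojan \cite{Tr} obtained uniform asymptotics for isotropic random walks on affine buildings, where the exponent is also a Legendre transform. These works rely on the rotational invariance of the kernel.

Without this invariance, Bougerol \cite{Bo} found the asymptotics on compact sets, for walks whose support generates $G$ as a closed semigroup; see also Kogler \cite{Ko}. Varopoulos \cite{Va} classified the on-diagonal decay on general Lie groups. Gaussian estimates on semisimple groups are due to Alexopoulos and Lohou\'e \cite{AL}. Part ii) of Corollary \ref{c-strong} is of that nature, and we include it for comparison with \eqref{e-aronson}. For products of random matrices, Sert \cite{Se} proved a large deviation principle for the Cartan projection, and precise large deviations for the norm of a vector were obtained in \cite{BM,XGL}. To our knowledge, bounds with bounded ratio in the range $|H|\asymp t$ were not known for general left-invariant sub-Laplacians. Neither, it seems, were they known for general operators in which the drift is needed for \eqref{e-H}.

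Several tools below are borrowed. The description of open semigroups in Section \ref{s-att} is a version of the theory of San Martin and Tonelli \cite{SMT}, and we give direct proofs of what we need. The spectral approach to $\Lambda$ is classical \cite{AOP,BQ}, and its relation to the flag type was studied in \cite{SM}. The contour shift and the integration by parts in Section \ref{s-lower} are adapted from \cite{AJ}. What we add is the use of Harnack chains to pass from $\L$ to a rotationally invariant problem on a Levi subgroup. The same chains move every point away from the walls, so no expansion along the walls is needed.

Theorem \ref{th-main} complements the results of \cite{CPR} and does not contain them: the affine group is not reductive, our coefficients are constant, and our times are large. We also do not treat the boundary layers where $H/t$ approaches $\partial\V$, or where $x,y$ approach the boundaries of $SA$, $AS$.

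\section{Degenerate Hypoelliptic Operators on $G$}\label{s-hypo}

Since $G$ is unimodular, $p$ solves $\L'p=0$, where $\L'=\sum X_j^2-X_0-\partial_t$. This operator also satisfies \eqref{e-H}, and its own kernel is $p_t(g^{-1})$. The Chapman--Kolmogorov equation holds almost everywhere. By Fatou's lemma it gives, at every point,
\begin{equation}\label{e-CK}
 p_{t+s}(g)\ge\int_Gp_t(x)\,p_s(x^{-1}g)\,dx .
\end{equation}
In particular $\cS$ and $S$ are semigroups.

The number $|\kappa(g)|$ is the distance from $K$ to $gK$ in $G/K$, which is simply connected and has bounded non-positive curvature. Hence $(1+|\kappa|^2)^{1/2}$ is smooth, with bounded left-invariant derivatives of orders one and two. It\^o's formula then gives
\begin{equation}\label{e-mom}
 \E\,e^{a|\kappa(g_t)|}\le e^{a+C(a+a^2)t},\qquad a,t\ge0 .
\end{equation}
We shall also use the standard inequalities (see \cite{BQ})
\begin{equation}\label{e-lip}
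 |\ia(g)|\le|\kappa(g)|,\qquad|\kappa(xgy)-\kappa(g)|\le|\kappa(x)|+|\kappa(y)| .
\end{equation}

\begin{remark}\label{r-att}\rm
Let $\mathscr A$ be the set of pairs $(t,\gamma(t))$, where $t>0$ and $\gamma$ solves \eqref{e-control} for some $\omega\in L^2$. By the support theorem \cite{SV}, $\overline\cS=\overline{\mathscr A}$. Moreover $\cS$ is the interior of $\overline\cS$. Indeed, let $\zeta$ be an interior point. Since $(0,e)\in\overline\cS$, the open set $\zeta\cS^{-1}$ accumulates at $\zeta$. It therefore meets $\cS$, and $\zeta\in\cS\cS\subset\cS$. In the same way $S$ is the interior of $\overline S$.

Using large controls for a short time, we see that $(0,\exp(sX_j))\in\overline\cS$ for $s\in\R$ and $j\ge1$. So if $X_1,\dots,X_d$ generate $\g$, then $\cS=\,]0,\infty[\,\times G$.
\end{remark}

\subsection{Harnack inequality}

\begin{proposition}\label{p-harnack}
For every compact set $\mathcal Q\subset\cS$ there is a constant $C$ such that
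$$p_t(g)\le C\,p_{t+s}(gq),\qquad p_t(g)\le C\,p_{t+s}(qg)$$
for all $t\ge1$, $g\in G$ and $(s,q)\in\mathcal Q$.
\end{proposition}

\pf Choose $\eps\in\,]0,1[$, $c>0$ and an open neighborhood $O$ of $e$ such that $p_{s-s'}(y^{-1}q)\ge c$ for $(s,q)\in\mathcal Q$, $|s'|<\eps$ and $y\in O$. By \eqref{e-CK},
$$p_{t+s}(gq)\ge c\int_Op_{t+s'}(gy)\,dy,\qquad|s'|<\eps .$$
By hypoellipticity and the closed graph theorem, every integrable solution of $\L'f=0$ in $]-\eps,\eps[\,\times O$ satisfies $|f(0,e)|\le C\|f\|_{L^1}$. Applying this to $f(s',y)=p_{t+s'}(gy)$ gives the first inequality. The second is the first one for the kernel $p_t(g^{-1})$.\epf

\subsection{The attainable set}\label{s-att}

\begin{lemma}\label{l-compact}
Suppose that $kg\in S$, where $k$ commutes with $g$ and lies in a compact subgroup. Then for every integer $j$ there is $n\ge1$ with $k^jg^n\in S$. Consequently $S$ contains the exponential of a hyperbolic element.
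\end{lemma}

\pf Choose $n\ge1$ such that $k^{j-n}$ is so close to $e$ that $k^{j-n}kg\in S$. Then $k^jg^n=(k^{j-n}kg)(kg)^{n-1}\in S$.

The open set $S$ contains a regular element of $G$. Such an element lies in a Cartan subgroup \cite[Ch.~VII, \S8]{Kn}, so it is conjugate to a commuting product $ke^X$ with $k\in K$ and $X\in\a$. Now apply the first statement with $j=0$.\epf

We write $z=e^Z$ and fix $\tau$ with $(\tau,z)\in\cS$. Let $G_Z$ be the centralizer of $Z$, let $G_0$ be its identity component, and let $K_0=K\cap G_0$. Then $G_Z=G_0M$. The group $G_0$ belongs to the same class as $G$, with the same $\a$, with root system $\Sigma_0$ and with Weyl group $W_0$. We denote by $\overline{\a_0^+}\supset\overline{\a^+}$ its closed positive chamber, and set $\rho_0=\frac12\sum_{\alpha\in\Sigma_0^+}m_\alpha\alpha$. The vector $\rho-\rho_0$ is fixed by $W_0$.

Let $U$ and $\bar U$ be the connected subgroups whose Lie algebras are the sums of the $\g_\alpha$ with $\ip{\alpha}{Z}>0$ and with $\ip{\alpha}{Z}<0$. They are normalized by $G_Z$, and multiplication is a diffeomorphism of $\bar U\times G_Z\times U$ onto an open subset of $G$.

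The next lemma says that high powers of $z$ absorb large perturbations.

\begin{lemma}\label{l-absorb}
Let $\Omega\subset G$ be compact and let $s_0\ge0$. The following hold for all large $n$, all $x\in\Omega$ and all $|s|\le s_0$.
\begin{description}
\item[i)] If $\Omega\subset\bar UG_0$, then $(n\tau+s,z^nx)\in\cS$. If $\Omega\subset G_0U$, then $(n\tau+s,xz^n)\in\cS$.
\item[ii)] If $\Omega\subset AS$, then $(n\tau,z^nx)\in\cS$. If $\Omega\subset SA$, then $(n\tau,xz^n)\in\cS$.
\end{description}
In particular $G_0\subset SA\cap AS$.
\end{lemma}

\pf In each part we prove the first statement; the second is symmetric.

Let $\hat z=(\tau,z)$. Conjugation by $z$ contracts $\bar U$ and fixes $G_0$. So the connected group $\R\times\bar UG_0$ has an open neighborhood $O$ of the identity with $\hat zO\hat z^{-1}\subset O$ and $O\hat z\subset\cS$. For $o_1,\dots,o_n\in O$ we have
$$\hat z^no_1\cdots o_n=(o_1'\hat z)\cdots(o_n'\hat z)\in\cS,\qquad o_i'=\hat z^{\,n-i+1}o_i\hat z^{-(n-i+1)}\in O .$$
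The open sets $O^n$ increase to the whole group, which proves i).

The sets $\{x:(n\tau,z^nx)\in\cS\}$ are open and increase with $n$. They cover $AS$: if $a\in A$ and $(s,g)\in\cS$, then $(n\tau-s,z^na)\in\cS$ for large $n$ by i), and so $(n\tau,z^nag)\in\cS$. This proves ii).\epf

The maximality of $Z$ is used only in the following result.

\begin{proposition}\label{p-cell}
There are compact sets $\bar U_c\subset\bar U$ and $U_c\subset U$ such that $S\subset\bar U_c\,G_Z\,U_c$.
\end{proposition}

\pf {\bf Step 1.} The image $W'$ of the semigroup $S\cap M'A$ in the finite group $W$ is a subgroup. It contains $W_0$ by Lemma \ref{l-absorb}, since elements of $W_0$ have representatives in $K_0$. We claim that $W'=W_0$.

List the elements of $W'$ as $w_1,\dots,w_q$. Choose $x_0,\dots,x_q\in S\cap M'A$ such that $x_0\cdots x_{i-1}$ represents $w_i$ for each $i$, and such that $x_0\cdots x_q=me^X$ with $m\in M$, $X\in\a$. For large $n$, the element $z^ne^{-w_1^{-1}X}$ lies in $S$. Hence $S$ contains
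$$x_0\,\big(z^ne^{-w_1^{-1}X}\big)\,x_1\,z^n\,x_2\cdots x_{q-1}\,z^n\,x_q=m\,e^{nZ'},\qquad Z'=\sum_{w\in W'}wZ .$$
By Lemma \ref{l-compact}, $e^{n'Z'}\in S$ for some $n'\ge1$. The vector $Z'$ is fixed by $W'\supset W_0$, so all roots of $\Sigma_0$ vanish on it. By the maximality of $Z$, no other root does. The stabilizer of $Z'$ in $W$ is generated by the reflections it contains, so it equals $W_0$. Thus $W'=W_0$.

{\bf Step 2.} Let $g\in S$. By the Bruhat decomposition, $g=xmy$ with $x\in\bar UG_0$, $m\in M'$ and $y\in G_0U$. By Lemma \ref{l-absorb}, for large $n$,
$$z^nmz^n=(z^nx^{-1})\,g\,(y^{-1}z^n)\in S\cap M'A .$$
By Step 1, $m$ fixes $Z$. Therefore $S\subset\bar UG_ZU$.

{\bf Step 3.} Let $o$ be the base point of the compact manifold $G/G_ZU$. The set $\bar Uo$ is an open copy of $\bar U$, invariant under $z^{\pm1}$, and it contains $So$. Let $b\in\overline{So}$. The open set $S^{-1}zb$ contains $b$, so it meets $So$. Thus $zb\in So\subset\bar Uo$, and $b\in\bar Uo$. So $\overline{So}$ is a compact subset of $\bar Uo$, which gives $\bar U_c$. The same argument on $\bar UG_Z\backslash G$ gives $U_c$.\epf

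Let $M_*$ be a set of representatives of the finite group $M/(M\cap K_0)$. Every $g\in\bar UG_ZU$ can be written as
\begin{equation}\label{e-decomp}
 g=\bar u\,k_1\,e^{\kappa_0(g)}m\,k_2\,u,\qquad \bar u\in\bar U,\quad k_1,k_2\in K_0,\quad m\in M_*,\quad u\in U,
\end{equation}
with a unique $\kappa_0(g)\in\overline{\a_0^+}$. On $G_0$, the map $\kappa_0$ is the Cartan projection of $G_0$. For each $m$, Haar measure is given in the coordinates \eqref{e-decomp}, with $H=\kappa_0(g)$, by a constant multiple of
\begin{equation}\label{e-haar}
 e^{2\ip{\rho-\rho_0}{H}}\,\delta_0(H)\,d\bar u\,dk_1\,dH\,dk_2\,du,\qquad
 \delta_0(H)=\prod_{\alpha\in\Sigma_0^+}\big(2\sinh\ip{\alpha}{H}\big)^{m_\alpha},
\end{equation}
see \cite[Ch.~VIII]{Kn} and \cite[Ch.~2]{GV}. For $R>0$ we put
$$\a_R=\{H\in\a:\ \ip{\alpha}{H}\ge R\ \text{ for all }\alpha\in\Sigma_0^+\}.$$
Then $\delta_0(H)\le e^{2\ip{\rho_0}{H}}$ on $\overline{\a_0^+}$, and $\delta_0(H)\asymp e^{2\ip{\rho_0}{H}}$ on $\a_1$.

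\subsection{Harnack chains}

\begin{proposition}\label{p-chain}
Let $r\ge0$, and let $\Omega_+\subset SA$ and $\Omega_-\subset AS$ be compact. There are an integer $n\geq 1$ and a constant $C$ such that
\begin{equation}\label{e-chain}
 p_t(g)\le C\,p_{t+n\tau}\big(x\,e^{H+nZ}\,y\big)
\end{equation}
whenever $t\ge1$, $g\in S$, $H\in\a$, $|H-\kappa_0(g)|\le r$, $x\in\Omega_+$ and $y\in\Omega_-$. Moreover, there is a constant $C_0$ such that
\begin{equation}\label{e-kk}
 |\kappa(g)-\kappa_0(g)|\le C_0\qquad\text{for all }g\in S .
\end{equation}
\end{proposition}

\pf Write $g\in S$ as in \eqref{e-decomp}. By Proposition \ref{p-cell}, $\bar u\in\bar U_c$ and $u\in U_c$. Put
$$q_1=z^j(\bar uk_1)^{-1},\qquad q_2=(k_2u)^{-1}e^{H-\kappa_0(g)}z^j .$$
By Lemma \ref{l-absorb} i), for each large $j$ the points $(j\tau,q_1)$ and $(j\tau,q_2)$ lie in a compact subset of $\cS$ that does not depend on $g$ or $H$. We have
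$$q_1gq_2=m\,e^{H+2jZ}\in S .$$
Lemma \ref{l-compact} then shows that $m^{-1}\in SA$. Only finitely many $m$ occur. So, by Lemma \ref{l-absorb} ii), we can fix $j$ so large that $(j\tau,m^{-1}z^j)$, $(j\tau,xz^j)$ and $(j\tau,z^jy)$ also lie in a fixed compact subset of $\cS$. Now
\begin{equation}\label{e-prod}
 (xz^j)\,q_1\,g\,q_2\,(m^{-1}z^j)\,(z^jy)=x\,e^{H+5jZ}\,y ,
\end{equation}
and five applications of Proposition \ref{p-harnack} give \eqref{e-chain} with $n=5j$.

To prove \eqref{e-kk}, we first note that if $X\in\a$, $e^X\in S$ and $\ip{\alpha}{Z}>0$, then $\ip{\alpha}{X}\ge0$. Indeed, take a small $Y\ne0$ in $\g_{-\alpha}$, so that $\exp(Y)z\in S$. For every integer $i\ge1$, the element $e^{iX}\exp(Y)z$ of $S$ has $\bar U$-component $\exp(e^{-i\ip{\alpha}{X}}Y)$. These components must stay in $\bar U_c$, which forces $\ip{\alpha}{X}\ge0$.

By \eqref{e-prod} with $r=0$ and $x=y=e$, there is a fixed $n$ such that $e^{\kappa_0(g)+nZ}\in S$ for all $g\in S$. Hence $\kappa_0(g)+nZ\in\overline{\a^+}$, and \eqref{e-kk} follows from \eqref{e-decomp} and \eqref{e-lip}.\epf

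\section{Elements of Spectral theory}\label{s-spec}

\subsection{Transfer operators}

Let $b_0$ be the base point of the flag manifold $G/MAN=K/M$. For $k\in K$ put $\sigma(g,kb_0)=\ia(gk)$. Then
$$\sigma(gg',b)=\sigma(g,g'b)+\sigma(g',b),\qquad|\sigma(g,b)|\le|\kappa(g)| .$$
The compact set $\cC=\overline{Sb_0}$ satisfies $S\cC\subset\cC$. Since $G_Zb_0=K_0b_0$, Lemma \ref{l-absorb} and Proposition \ref{p-cell} give
\begin{equation}\label{e-C}
 K_0b_0\subset\cC\subset\bar U_cK_0b_0 .
\end{equation}
For $b=\bar ukb_0\in\cC$ let $q_b=z^n(\bar uk)^{-1}$, with $n$ large and fixed, and let $t_1=n\tau$. By Lemma \ref{l-absorb},
\begin{equation}\label{e-qb}
 q_bb=b_0,\qquad\{(t_1+s,q_b):\ b\in\cC,\ |s|\le1\}\ \text{ lies in a compact subset of }\cS .
\end{equation}

Since $g_t\in S$ almost surely, for $t>0$ and $\mu$ in the complexification $\a_{\mathbb C}$ we can define
$$T^t_\mu f(b)=\E\big[e^{\ip{\mu}{\sigma(g_t,b)}}f(g_tb)\big],\qquad f\in C(\cC),\quad b\in\cC .$$
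Here the inner product is extended bilinearly. Extending $f$ by zero, we have for $b=kb_0$
$$T^t_\mu f(b)=\int_Gp_t(gk^{-1})\,e^{\ip{\mu}{\ia(g)}}f(gb_0)\,dg .$$
By \eqref{e-mom}, the map $k\mapsto p_t(\cdot\,k^{-1})$ is continuous from $K$ to $L^1(e^{|\mu||\kappa(g)|}dg)$. So $T^t_\mu$ is a compact operator on $C(\cC)$, by the Arzel\`a--Ascoli theorem. These operators form a semigroup, are holomorphic in $\mu$, and are uniformly bounded when $t$ and $\mu$ are bounded.

\begin{proposition}\label{p-spec}
The limit $\Lambda$ in \eqref{e-Lambda} exists and extends holomorphically to a neighborhood of $\a$ in $\a_{\mathbb C}$. Locally uniformly in this neighborhood,
\begin{equation}\label{e-conv}
 e^{-t\Lambda(\mu)}\,T^t_\mu\longrightarrow\Pi_\mu\quad\text{in norm as }t\to\infty .
\end{equation}
For real $\mu$, the operator $\Pi_\mu$ maps strictly positive functions to strictly positive functions. For $\mu$ in a compact subset of $\a$ there are $c,C>0$ such that
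\begin{equation}\label{e-gap}
 \|T^t_{\mu+i\xi}\|\le C\exp\big(t\Lambda(\mu)-ct\min(1,|\xi|^2)\big),\qquad\xi\in\a,\quad t>0 .
\end{equation}
The Hessian of $\Lambda$ is positive definite on $\a$.
\end{proposition}

\pf Let $\mu$ be real, and let $f\ge0$ be a nonzero element of $C(\cC)$. Then $f(gb_0)>0$ for some $(s,g)\in\cS$. Take an integer $j$ with $|j-t_1-s|\le1$. By \eqref{e-qb}, $(j,gq_b)\in\cS$ and $f(gq_bb)>0$ for every $b\in\cC$. Hence $T^j_\mu f>0$ on $\cC$.

We apply the Krein--Rutman theorem \cite[Theorem 6.3]{KR}. It concerns a compact positive operator which maps each nonzero element of a solid cone into the interior of the cone after finitely many iterations. It states that such an operator has a simple positive eigenvalue, larger than the modulus of all other eigenvalues, with an eigenvector interior to the cone and a positive eigenfunctional. For $T^1_\mu$, call the eigenvalue $e^{\Lambda(\mu)}$, the eigenfunction $\phi_\mu>0$, and the spectral projection $\Pi_\mu$. We normalize $\phi_\mu=\Pi_\mu1$.

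By analytic perturbation theory \cite{Ka}, $\Lambda$ and $\Pi$ are holomorphic near $\a$, and \eqref{e-conv} holds along integer times. The operator $T^s_\mu$ commutes with $\Pi_\mu$, so it acts on the range of $\Pi_\mu$ by a scalar. For real $\mu$ this scalar is positive, multiplicative in $s$ and locally bounded, so it equals $e^{s\Lambda(\mu)}$. By analytic continuation the same is true for complex $\mu$. This gives \eqref{e-conv}. Since $\E\,e^{\ip{\mu}{\ia(g_t)}}=T^t_\mu1(b_0)$, it also gives \eqref{e-Lambda}.

We turn to \eqref{e-gap}. By \eqref{e-qb} there are a compact neighborhood $O$ of $e$, a ball $D\subset\a$ centered at $0$, and $c_1>0$, such that
$$p_{t_1}(g\,ke^Xk^{-1})\ge c_1\qquad\text{for } b\in\cC,\ g\in q_bO,\ k\in K,\ X\in D .$$
Fix $b=kb_0\in\cC$ and write $g^X=g\,ke^Xk^{-1}$. Then
$$g^Xb=gb,\qquad\sigma(g^X,b)=\sigma(g,b)+X .$$
Let $\eta$ be the image of the measure $c_1|D|^{-1}dg\,dX$ on $q_bO\times D$ under $(g,X)\mapsto g^X$. By right invariance of Haar measure, $\eta\le p_{t_1}dg$. The contribution of $\eta$ to $T^{t_1}_{\mu+i\xi}f(b)$ equals
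$$c_1J(\mu+i\xi)\int_{q_bO}e^{\ip{\mu+i\xi}{\sigma(g,b)}}f(gb)\,dg,\qquad J(\mu)=\frac1{|D|}\int_De^{\ip{\mu}{X}}dX .$$
For bounded real $\mu$ we have
$$J(\mu)-|J(\mu+i\xi)|\ge c\,(1-|J(i\xi)|)\ge c'\min(1,|\xi|^2).$$
We estimate the contribution of $p_{t_1}dg-\eta$ by absolute values. If $|f|\le\phi_\mu$, we obtain
$$|T^{t_1}_{\mu+i\xi}f|\le T^{t_1}_\mu\phi_\mu-c\min(1,|\xi|^2)\le e^{t_1\Lambda(\mu)}\big(1-c'\min(1,|\xi|^2)\big)\phi_\mu .$$
The constants are locally uniform in $\mu$, because $\phi_\mu$ is continuous in $\mu$. Iteration gives \eqref{e-gap}. It follows that
\begin{equation}\label{e-quad}
 \mathrm{Re}\,\Lambda(\mu+i\xi)\le\Lambda(\mu)-c|\xi|^2
\end{equation}
for small $\xi$, so the Hessian is positive definite.\epf

By convex duality \cite[Theorem 26.5]{Ro}, $\nabla\Lambda$ is an analytic diffeomorphism of $\a$ onto the interior of the convex set $\{I<\infty\}$. This interior is therefore $\V$. The function $I$ is analytic on it, with positive definite Hessian.

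\begin{remark}\rm
The function $w(g)=\ip{\mu}{\ia(g)}+\log\phi_\mu(gb_0)$ satisfies $\E\,e^{w(g_tg)}=e^{t\Lambda(\mu)+w(g)}$ on $S$. Denoting by $\hat X_j$ the right-invariant fields, we get
$$\sum_{j=1}^d\big(\hat X_j^2w+(\hat X_jw)^2\big)+\hat X_0w=\Lambda(\mu).$$
So the first order Hamilton--Jacobi--Bellman equation used in \cite{CPR} is replaced, for large times, by its viscous ergodic version.
\end{remark}

\subsection{The spherical transform}

The spherical functions of $G_0$ are
$$\varphi_\lambda(x)=\int_{K_0}e^{\ip{\lambda-\rho_0}{\ia(xk)}}dk,\qquad\lambda\in\a_{\mathbb C}.$$
They are entire and $W_0$-invariant in $\lambda$. If $x=k_1e^Hmk_2\in G_Z$, the same integral equals $\varphi_\lambda(e^H)$, because $M$ normalizes $K_0$ and $\ia$ is right $M$-invariant. Put
$$\cH_t(\lambda)=\E\,\varphi_\lambda\big(e^{\kappa_0(g_t)}\big),\qquad\Lambda_0(\lambda)=\Lambda(\lambda-\rho_0).$$

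\begin{lemma}\label{l-sph}
The function $\cH_t$ is entire, and $\cH_t$ and $\Lambda_0$ are $W_0$-invariant. In a neighborhood of $\a$ in $\a_{\mathbb C}$, the functions $\psi_t=e^{-t\Lambda_0}\cH_t$ converge locally uniformly, as $t\to\infty$, to a function $\psi_\infty$ that is positive on $\a$. For $\lambda$ in a compact subset of $\a$,
\begin{equation}\label{e-Hgap}
 |\cH_t(\lambda+i\xi)|\le C\exp\big(t\Lambda_0(\lambda)-ct\min(1,|\xi|^2)\big),\qquad\xi\in\a .
\end{equation}
\end{lemma}

\pf The map $(\bar u,b)\mapsto\bar ub$ is injective on the compact set $\bar U_c\times K_0b_0$, since $\bar u$ is recovered by projecting to $G/G_ZU$. By \eqref{e-C}, the formula $\beta(\bar ub)=\sigma(\bar u,b)$ therefore defines a continuous function $\beta:\cC\to\a$.

Let $g=\bar uxu\in S$ with $x\in G_Z$, and let $k\in K_0$. Since $k^{-1}uk\in N$,
$$\sigma(g,kb_0)=\ia(\bar uxk)=\sigma(\bar u,xkb_0)+\ia(xk)=\beta(gkb_0)+\ia(xk).$$
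Consequently
$$\cH_t(\lambda)=\int_{K_0}\Big(T^t_{\lambda-\rho_0}\,e^{-\ip{\lambda-\rho_0}{\beta}}\Big)(kb_0)\,dk .$$
Proposition \ref{p-spec} now gives the statements on $\psi_t$ and the bound \eqref{e-Hgap}. The invariance of $\cH_t$ follows from that of $\varphi_\lambda$, and it passes to $\Lambda_0=\lim t^{-1}\log\cH_t$.\epf

\section{The Saddle Point Method and The Lower Bound}\label{s-lower}

From now on we use \eqref{e-F} for all $H\in\overline{\a_0^+}$ with $H/t\in\V$. The function $(t,H)\mapsto tI(H/t)$ is homogeneous of degree one, so its gradient is bounded when $H/t$ stays in a compact subset of $\V$. This has the following consequence. Let $\K\subset\V$ be compact, let $\K'\subset\V$ be a compact neighborhood of $\K$, and let $r>0$. If $t$ is large, $H/t\in\K$ and $H,H'\in\overline{\a_0^+}$, then
\begin{equation}\label{e-slow}
 |t'-t|+|H'-H|\le r\quad\Longrightarrow\quad H'/t'\in\K'\ \text{ and }\ F(t',H')\asymp F(t,H).
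\end{equation}

\subsection{Spherical inversion}

We recall three facts about $G_0$ from \cite[Chapters 3, 4 and 6]{GV}. If $\Sigma_0=\emptyset$, they reduce to Fourier inversion on $\a$. Let
$$\varpi(\lambda)=\prod_{\alpha\in\Sigma_0^{++}}\ip{\alpha}{\lambda},\qquad\nu=\deg\varpi .$$
Let $\mathcal T$ be the open tube of those $\lambda\in\a_{\mathbb C}$ whose real part is within a small fixed distance of $\overline{\a_0^+}$.

\begin{description}
\item[(a)] Let $\chi\in C_c^\infty(G_0)$ be $K_0$-bi-invariant. Then $\hat\chi(\lambda)=\int\chi\,\varphi_\lambda$ is entire and rapidly decreasing in $\mathrm{Im}\,\lambda$, locally uniformly in $\mathrm{Re}\,\lambda$. With a constant $c_0>0$,
$$\chi(x)=c_0\int_\a\hat\chi(i\xi)\,\varphi_{-i\xi}(x)\,\frac{d\xi}{\mathbf c(i\xi)\,\mathbf c(-i\xi)} ,$$
and the denominator is $W_0$-invariant. Moreover
$$\int_{K_0}\varphi_\lambda(ykx)\,dk=\varphi_\lambda(y)\varphi_\lambda(x),\qquad\varphi_{-\lambda}(y^{-1})=\varphi_\lambda(y).$$

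\item[(b)] By the Gindikin--Karpelevich formula, $1/\mathbf c(\lambda)=\varpi(\lambda)\,\mathbf b(\lambda)^{-1}$. The function $\mathbf b^{-1}$ is holomorphic on $\mathcal T$ and positive at its real points. It has polynomial growth in $\mathrm{Im}\,\lambda$, locally uniformly in $\mathrm{Re}\,\lambda$.

\item[(c)] For $H$ interior to $\overline{\a_0^+}$ and regular $\lambda\in i\a$, Harish-Chandra's expansion, in the form given by Gangolli, reads
$$\varphi_{-\lambda}(e^H)=\delta_0(H)^{-1/2}\sum_{w\in W_0}\mathbf c(-w\lambda)\,e^{-\ip{w\lambda}{H}}\,\Xi(w\lambda,H),\qquad
\Xi(\lambda,H)=\sum_qa_q(\lambda)\,e^{-\ip{q}{H}} .$$
Here $q$ runs over the combinations of elements of $\Sigma_0^+$ with even non-negative integer coefficients, $a_0=1$, and
$$\ip{q}{q+2\lambda}\,a_q=\sum_{q'\ne0}V_{q'}\,a_{q-q'} .$$
The series $\sum_{q\ne0}V_qe^{-\ip{q}{H}}$ is the expansion of a fixed linear combination of the functions $\sinh^{-2}\ip{\alpha}{H}$, $\alpha\in\Sigma_0^+$.
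\end{description}

On $\mathcal T$ we have $\mathrm{Re}\,\ip{q}{q+2\lambda}\ge c>0$ for all $q\ne0$. For $H\in\a_R$ with $R$ large, the recursion thus gives
$$\sum_q|a_q|\,e^{-\ip{q}{H}}\le\Big(1-c^{-1}\sum_{q\ne0}|V_q|\,e^{-\ip{q}{H}}\Big)^{-1}.$$
So $\Xi(\cdot,H)$ is holomorphic on $\mathcal T$, and
\begin{equation}\label{e-Xi}
 |\Xi(\lambda,H)-1|\le Ce^{-2R},\qquad\lambda\in\mathcal T,\quad H\in\a_R .
\end{equation}

\subsection{Local probabilities away from the walls}

\begin{proposition}\label{p-local}
For every compact set $\K\subset\V$ there are positive constants $R,T,c,C$ such that, for $t\ge T$ and $H\in\a_R$ with $H/t\in\K$,
$$\P\big(|\kappa_0(g_t)-H|\le2\big)\ge c\,F(t,H),\qquad\P\big(|\kappa_0(g_t)-H|\le1\big)\le C\,F(t,H).$$
\end{proposition}

\pf {\bf Step 1: smoothing.} Fix a smooth $K_0$-bi-invariant probability density $\chi$ on $G_0$, supported in $\{|\kappa_0|\le1\}$. Let $k$ be uniform on $K_0$ and let $y$ have density $\chi$, with $k$, $y$ and $g_t$ independent. The product $k\,e^{\kappa_0(g_t)}y$ has the bi-invariant density
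$$f_t(x)=\E\int_{K_0}\chi\big(e^{-\kappa_0(g_t)}k'x\big)\,dk' .$$
Its Cartan projection has a density proportional to $\delta_0(H)f_t(e^H)$. By \eqref{e-lip} for $G_0$, this projection is within distance $1$ of $\kappa_0(g_t)$. In view of \eqref{e-slow}, it therefore suffices to prove that, for every compact $\K\subset\V$ and for $R$ and $t$ large enough,
\begin{equation}\label{e-goal}
 \delta_0(H)f_t(e^H)\asymp F(t,H),\qquad H\in\a_R,\quad v:=H/t\in\K .
\end{equation}

{\bf Step 2: the contour shift.} By (a) and Fubini's theorem, $f_t$ is given by the inversion formula with $\cH_t\hat\chi$ in place of $\hat\chi$. Insert (c). By $W_0$-invariance all the terms contribute equally, and by (b) we obtain
\begin{equation}\label{e-int}
 \delta_0(H)^{1/2}f_t(e^H)=c_0|W_0|\int_\a\cH_t(\lambda)\,e^{-\ip{\lambda}{H}}\,\varpi(\lambda)\,\frac{\hat\chi(\lambda)}{\mathbf b(\lambda)}\,\Xi(\lambda,H)\,d\xi,
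\end{equation}
with $\lambda=i\xi$. The integrand is holomorphic on $\mathcal T$ and rapidly decreasing in $\xi$. So \eqref{e-int} also holds with $\lambda=\lambda_0+i\xi$, for any $\lambda_0\in\overline{\a_0^+}$.

For $\alpha\in\Sigma_0$ let $\partial_\alpha$ be the derivative in the direction $\alpha$. By invariance, $\partial_\alpha\Lambda_0$ vanishes on $\alpha^\perp$. Also $\partial_\alpha^2\Lambda_0>0$. Hence
\begin{equation}\label{e-sign}
 \ip{\alpha}{\nabla\Lambda_0(\lambda)}\big/\ip{\alpha}{\lambda}\quad\text{is a positive analytic function on }\a .
\end{equation}
In particular, the solution $\lambda_0$ of $\nabla\Lambda_0(\lambda_0)=v$ lies in $\overline{\a_0^+}$, and we use it in \eqref{e-int}. It stays in a compact set, and
$$\mathcal E:=e^{t\Lambda_0(\lambda_0)-\ip{\lambda_0}{H}}=e^{-tI(v)-\ip{\rho_0}{H}} .$$

{\bf Step 3: the factor $\varpi$.} This factor can be as small as $t^{-\nu}$ at the saddle point, and we must extract it before applying Laplace's method. Write
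$$\Big(\prod_{\alpha\in\Sigma_0^{++}}\partial_\alpha\Big)e^{t\Lambda_0}=e^{t\Lambda_0}\sum_{j=0}^\nu t^{\nu-j}P_j,\qquad P_0=\varpi(\nabla\Lambda_0),$$
with $P_j$ holomorphic near $\a$. Each reflection of $W_0$ changes the sign of $\varpi$ and preserves $\Lambda_0$. So it changes the sign of every $P_j$, and $P_j$ is divisible by $\varpi$. Therefore
\begin{equation}\label{e-div}
 \Big(\prod_{\alpha\in\Sigma_0^{++}}\partial_\alpha\Big)e^{t\Lambda_0}=t^\nu\,\varpi\,\theta_t\,e^{t\Lambda_0},
\end{equation}
where the holomorphic functions $\theta_t$ converge locally uniformly to $\theta_\infty=\varpi(\nabla\Lambda_0)/\varpi$. By \eqref{e-sign}, $\theta_\infty>0$ on $\a$.

Let $\zeta\in C_c^\infty(\a)$ equal $1$ near $0$ and be supported in $|\xi|\le\delta$. Define
$$\mathcal B(\xi)=\zeta(\xi)\,\frac{\psi_t(\lambda)\,\hat\chi(\lambda)\,\Xi(\lambda,H)}{\mathbf b(\lambda)\,\theta_t(\lambda)},\qquad\lambda=\lambda_0+i\xi .$$
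We take $\delta$ small, depending only on $\K$, and $t$ large. By Lemma \ref{l-sph}, \eqref{e-Xi} and Cauchy's estimates, each derivative of $\mathcal B$ is then bounded independently of $t$, $H$ and $R$.

By \eqref{e-Hgap}, the part of the integral in \eqref{e-int} that carries the factor $1-\zeta$ is $O(e^{-ct})\,\mathcal E$. In the part that carries $\zeta$ we use \eqref{e-div} and integrate by parts, with $\partial_\alpha=-i\ip{\alpha}{\nabla_\xi}$. This part becomes
$$t^{-\nu}\int e^{t\Lambda_0(\lambda)-\ip{\lambda}{H}}\prod_{\alpha\in\Sigma_0^{++}}\big(\ip{\alpha}{H}-\partial_\alpha\big)\mathcal B\,d\xi
=\varpi(v)\int_{|\xi|\le\delta}e^{t\Lambda_0(\lambda)-\ip{\lambda}{H}}\big(\mathcal B+O(R^{-1})\big)\,d\xi .$$
The last equality holds because each derivative that falls on $\mathcal B$ replaces a factor $\ip{\alpha}{H}\ge R$.

{\bf Step 4: Laplace's method.} Put $\xi=\xi'/\sqrt t$. By \eqref{e-quad}, $\mathcal E^{-1}e^{t\Lambda_0(\lambda)-\ip{\lambda}{H}}$ is bounded in modulus by $e^{-c|\xi'|^2}$. By Taylor's formula, its difference from $\exp\big(-\frac12\ip{\Lambda_0''(\lambda_0)\xi'}{\xi'}\big)$ tends to $0$, uniformly for bounded $\xi'$ and $\lambda_0$. Since $\varpi(v)\ge t^{-\nu}$, the term $O(e^{-ct})\,\mathcal E$ is negligible. Using \eqref{e-Xi} once more, we find that the integral in \eqref{e-int} equals
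$$t^{-\ell/2}\,\varpi(v)\,\mathcal E\,\left(\frac{(2\pi)^{\ell/2}\,\psi_\infty(\lambda_0)\,\hat\chi(\lambda_0)}{\mathbf b(\lambda_0)\,\theta_\infty(\lambda_0)\sqrt{\det\Lambda_0''(\lambda_0)}}+O(R^{-1})+o(1)\right)$$
as $t\to\infty$, uniformly in $H$. The fraction is continuous and positive on $\overline{\a_0^+}$. So for large $R$ and $t$ the bracket is bounded above and below. On $\a_R$ we have $\delta_0(H)^{1/2}\asymp e^{\ip{\rho_0}{H}}$ and $\ip{\alpha}{H}\asymp1+\ip{\alpha}{H}$ for $\alpha\in\Sigma_0^+$. This proves \eqref{e-goal}.\epf

\subsection{Lower bound in Theorem \ref{th-main}}

Given $\K$, we fix a compact neighborhood $\K'\subset\V$ of $\K$. We let $R$ be the constant of Proposition \ref{p-local} for $\K'$. We then fix $H_*\in\a$ such that the closed unit ball centered at $H_*$ lies in $\a_R\cap\a_1$. The sets $\a_R$ are invariant under translation by $\R Z$ and by $\overline{\a_0^+}$.

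\begin{proposition}\label{p-lower}
The bound \eqref{e-lower} holds for all large $t$ and all $H\in\overline{\a_0^+}$ with $H/t\in\K$.
\end{proposition}

\pf Let $n$ be given by Proposition \ref{p-chain} for $\Omega_\pm$ and $r=|H_*|+2$. Put
$$t'=t-n\tau,\qquad H'=H-nZ+H_*\in\a_R,\qquad\mathcal D=\{g\in S:\ |\kappa_0(g)-H'|\le2\}.$$
By \eqref{e-slow} and Proposition \ref{p-local}, $\int_{\mathcal D}p_{t'}\ge cF(t,H)$ for large $t$. By Proposition \ref{p-cell} and \eqref{e-haar}, the Haar measure of $\mathcal D$ is at most $Ce^{2\ip{\rho}{H}}$. Hence there is $g\in\mathcal D$ with
$$p_{t'}(g)\ge c\,e^{-2\ip{\rho}{H}}F(t,H).$$
Since $|H-nZ-\kappa_0(g)|\le r$, inequality \eqref{e-chain} gives $p_{t'}(g)\le C\,p_t(xe^Hy)$.\epf

\section{Upper Bound and Proof of the Main Theorem}\label{s-upper}

\begin{proposition}\label{p-upper}
The bound \eqref{e-upper} holds for all large $t$ and all $H\in\overline{\a^+}$ with $H/t\in\K$.
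\end{proposition}

\pf Let $g=xe^Hy$ with $x,y\in\Omega$. We may assume that $g\in S$. By \eqref{e-lip} and \eqref{e-kk}, $|\kappa_0(g)-H|\le r_0$, with $r_0$ independent of $x$, $y$ and $H$.

The open sets $SA$ and $AS$ contain $K_0$. So there are compact neighborhoods $\bar U_1$ and $U_1$ of the identity in $\bar U$ and $U$ such that $\bar U_1K_0\subset SA$ and $K_0U_1\subset AS$. Let $n$ be given by Proposition \ref{p-chain} for these two sets and for $r=r_0+|H_*|+1$. Put
$$H'=H+H_*+nZ,\qquad\mathcal D=\bigcup_{|H''-H'|\le1}\bar U_1K_0\,e^{H''}K_0U_1 .$$
By \eqref{e-chain}, $p_t(g)\le C\,p_{t+n\tau}(g')$ for every $g'\in\mathcal D$. All the vectors $H''$ lie in $\a_1$. Hence $|\kappa_0-H'|\le1$ on $\mathcal D$, and by \eqref{e-haar} the Haar measure of $\mathcal D$ is at least $ce^{2\ip{\rho}{H}}$. Integrating over $\mathcal D$, and using Proposition \ref{p-local} and \eqref{e-slow}, we get
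$$c\,e^{2\ip{\rho}{H}}\,p_t(g)\le C\,\P\big(|\kappa_0(g_{t+n\tau})-H'|\le1\big)\le C'F(t,H),$$
which is \eqref{e-upper}.\epf

\noindent{\sc Proof of Proposition \ref{p-Lambda}.}\ Recall that $\rho-\rho_0$ is fixed by $W_0$. Everything except \eqref{e-V} was therefore proved in Section \ref{s-spec}.

Let $v\in\V$. The set $\V=\nabla\Lambda_0(\a)$ is $W_0$-invariant, so $e^{tv}=ke^{tv^+}k^{-1}$ with $k\in K_0$ and $v^+\in\V\cap\overline{\a_0^+}$. Proposition \ref{p-lower} with $\Omega_\pm=K_0$ shows that $p_t(e^{tv})>0$ for large $t$.

Conversely, let $(s,e^H)\in\cS$. By Proposition \ref{p-harnack}, $p_{1+js}(xe^{jH})\ge C^{-j}p_1(x)$ for all $x\in G$ and $j\ge1$. Since $\ia(xe^{jH})=\ia(x)+jH$, integration gives
$$\E\,e^{\ip{\mu}{\ia(g_{1+js})}}\ge C^{-j}e^{j\ip{\mu}{H}}\,\E\,e^{\ip{\mu}{\ia(g_1)}} .$$
Thus $s\Lambda(\mu)\ge\ip{\mu}{H}-\log C$ for all $\mu$, and $I(H/s)<\infty$. The right-hand side of \eqref{e-V} is therefore an open subset of $\{I<\infty\}$, and so it lies in $\V$.\epf

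\noindent{\sc Proof of Theorem \ref{th-main}.}\ The two bounds are Propositions \ref{p-lower} and \ref{p-upper}. For the last statement, suppose that $t\ge1$ and $p_t(g)>0$. Apply \eqref{e-chain} with $r=C_0$, $H=\kappa(g)$ and $x=y=e$. By \eqref{e-V},
$$\frac{\kappa(g)+nZ}{t+n\tau}\in\V ,$$
with $n$ fixed. If $\kappa(g)/t$ is bounded, it is thus within $O(1/t)$ of $\V$. For large $t$ it cannot lie in a given compact set disjoint from $\overline\V$.\epf

\noindent{\sc Proof of Corollary \ref{c-strong}.}\ By Remark \ref{r-att}, $p_t>0$ everywhere. So $Z=0$, and $\V=\a$ by \eqref{e-V}. For $t\ge T$, part i) is Theorem \ref{th-main} with $\Omega=\Omega_\pm=K$. For $1\le t\le T$ it follows by continuity and compactness.

Let $G$ be semisimple. The function $I(v)+\ip{\rho}{v}$ is the Legendre transform of $\Lambda_0$. Both functions are $W$-invariant with positive definite Hessian, and $W$ fixes no nonzero vector. So both have their minimum at $0$, and
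$$I(v)+\ip{\rho}{v}+\Lambda(-\rho)\asymp|v|^2\qquad\text{for }|v|\le R .$$
Hence ii) follows from i) when $|H|\le Rt$.

Now let $|H|\ge Rt$, with $R\ge1$. Then $|\log Q(t,H)|\le C|H|\le CR^{-1}|H|^2/t$. It is therefore enough to show, for large $R$ and with constants independent of $R$, that
\begin{equation}\label{e-crude}
 c\,e^{-C|H|^2/t}\le p_t(g)\le C\,e^{-c|H|^2/t}.
\end{equation}
Let $O$ be the open unit ball of a left-invariant Riemannian metric on $G$. By Proposition \ref{p-harnack}, $p_t(g)\le C\,\P(g_{t+1}\in gO)$. The upper bound in \eqref{e-crude} follows from Chebyshev's inequality and \eqref{e-mom}, with $a$ a small multiple of $|H|/t$.

For the lower bound we use small time large deviations \cite{Az}. They give $\liminf_{h\to0}h\log\P(g_h\in O')>-\infty$ for every open set $O'$ that can be reached from $e$ by a path of finite energy tangent to $X_1,\dots,X_d$. By Chow's theorem this covers every nonempty open set. By compactness,
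$$\P(g_h\in xO)\ge e^{-C/h}\qquad\text{for }x\in O^2,\quad 0<h\le1 .$$
Join $e$ to $g$ by points $e=x_0,\dots,x_j=g$ with $x_{i-1}^{-1}x_i\in O$ and $t\le j\le C|H|$. The Markov property, with $h=(t-\frac12)/j$, gives $\P(g_{t-1/2}\in gO)\ge e^{-2Cj^2/t}$. Since $p_{1/2}$ is bounded below on $O$, inequality \eqref{e-CK} gives the lower bound in \eqref{e-crude}.\epf

\end{document}
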